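\documentclass[10pt,oneside]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\bb}{\mathbb{B}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\arr}{\mathcal{A}}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\title{\bf Classification of minimum volume complex hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all complex hyperbolic $2$-manifolds of minimum volume, with no assumption on their cusps. There are nine up to biholomorphism and eight up to isometry. All of them are arithmetic, and each is obtained from a single periodic line arrangement in $\cc^2$ by dividing by a crystallographic group. Di Cerbo and Stover had classified the five that admit a smooth toroidal compactification. We also show that there are exactly ten smooth toroidal compactifications with $3\overline{c}_2=\overline{c}_1^2=6$.
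\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

One of the first questions to ask about a symmetric space is which of its manifold quotients have the least volume. For orientable cusped hyperbolic $3$-manifolds the answer is due to Cao and Meyerhoff \cite{CM}. This paper answers the question for \emph{complex hyperbolic surfaces}, by which we mean quotients $M=\bb/\Gamma$ of the unit ball $\bb\subset\cc^2$ by torsion-free lattices $\Gamma<\PU(2,1)$. The volume of $M$ is $\frac{8\pi^2}{3}e(M)$, where $e(M)$ is the Euler number. Compact quotients have $e(M)\ge3$, while a noncompact example of Hirzebruch \cite{Hir} has $e(M)=1$. The problem is therefore to list the surfaces of Euler number one.

Two partial classifications are known. Di Cerbo and Stover \cite{DS18} assumed that the parabolic elements of $\Gamma$ have no rotational part, so that $M$ has a smooth toroidal compactification. They found exactly five surfaces, all arithmetic. Stover \cite{Sto} assumed instead that $\Gamma$ is arithmetic, and proved that it is then contained in the Eisenstein--Picard modular group or in its sister. By a computer search he found eight manifolds whose groups lie in the intersection of these two lattices, but he did not enumerate the subgroups of either lattice separately. See \cite{Par, DX} for related constructions. Our main result needs none of these assumptions.

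\begin{theorem}\label{main}
There are exactly nine complex hyperbolic surfaces of Euler number one up to biholomorphism, and exactly eight up to isometry. Five of the nine have a smooth toroidal compactification. One is compactified by a singular Kummer surface blown up at one point. The other three are rational, and two of these three are complex conjugates of each other. The associated lattices are arithmetic and commensurable.
\end{theorem}

The nine surfaces are described explicitly in \S\ref{groups} and \S\ref{recap}. The theorem shows that the eight manifolds in the appendix to \cite{Sto} are all the manifolds of minimum volume. It also proves, for torsion-free lattices in $\PU(2,1)$, the folklore conjecture that minimum volume forces arithmeticity. The rotation-free case is \cite[Cor.\ 1.3]{DS18}.

\begin{corollary}\label{cor}
Every torsion-free lattice in $\PU(2,1)$ of minimum covolume is arithmetic, and has either two or four cusps.
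\end{corollary}

The same method carries the classification of \cite{DS18} to the next volume.

\begin{theorem}\label{second}
Up to biholomorphism there are exactly ten smooth toroidal compactifications $(X,D)$ with $3\overline{c}_2=\overline{c}_1^2=6$. In two cases $X$ is an Abelian surface blown up at two points, and in eight cases it is a bielliptic surface blown up at two points. The associated lattices are commensurable with those of Theorem \ref{main}.
\end{theorem}

Thus exactly fifteen smooth toroidal compactifications have smaller volume than a fake projective plane. Bielliptic examples of every Euler number were constructed in \cite{DS17}. We do not classify the surfaces of Euler number two whose cusps have rotational part.

The proof in \cite{DS18} starts from the Kodaira--Enriques classification and obtains arithmeticity at the end. Once rotations are allowed, the compactification is singular and its Chern numbers no longer determine its birational type. We therefore follow the order used for fake projective planes \cite{Kli, Yeu, PY}, and prove arithmeticity first. For this we use the Hodge theory of Galois conjugate representations, as in Baldi--Ullmo \cite{BU}, and we compare the volume of $M$ with the volume pulled back by a period map. Ratios of this kind were introduced as commensurability invariants by Kappes--M\"oller \cite{KM} and McMullen \cite{McM}. Stover's argument then places $\Gamma$ in one of two maximal lattices. The main step is to find all torsion-free subgroups of index $72$ in these lattices. We do this by hand, by showing that Noether's formula leaves essentially one possibility for the ramification at the cusps.

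The paper is organized as follows. Section \ref{prelim} gives Noether's formula for singular toroidal compactifications, and Section \ref{arith} proves arithmeticity. In Section \ref{orbifolds} we build the two maximal lattices from Hirzebruch's example and reduce the problem to their subgroups. These subgroups are studied in Sections \ref{picard} and \ref{sister}. The outcome is a question about crystallographic groups, which is solved in Section \ref{groups}. We collect the examples in \S\ref{recap} and finish the proofs in \S\ref{proofs}.

\section{Preliminaries}\label{prelim}

Let $\Gamma<\PU(2,1)$ be a nonuniform lattice, possibly with torsion, and let $e=e(\Gamma)$ be the orbifold Euler number of $M=\bb/\Gamma$. Let $\Delta$ be the stabilizer of a cusp. We use Siegel coordinates $\bb=\{\im s>|z|^2\}$ with the cusp at infinity, scaled so that the vertical translations in $\Delta$ are generated by $T(z,s)=(z,s+1)$. The element $T$ is central in $\Delta$, and $\overline\Delta=\Delta/\langle T\rangle$ is a crystallographic group of the $z$-plane. The order $m\in\{1,2,3,4,6\}$ of its rotation group is the \emph{order} of the cusp.

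Put $q=\exp(2\pi is)$. The toroidal compactification $(X,D)$ of $M$ is obtained by adding the curve $D_i=\{q=0\}/\overline\Delta$ at each cusp. It is a projective surface with quotient singularities \cite{Ash, Mok}. The positive rational number $d_i=-D_i^2$ is the \emph{degree} of the cusp. The smooth toroidal compactifications are those for which $\Gamma$ is torsion-free and every cusp has order one.

Let $\Gamma'<\Gamma$ have finite index, and let $\Delta'=\Delta\cap\Gamma'$. The \emph{width} of this cusp of $\Gamma'$ is the least $w\ge1$ with $T^w\in\Gamma'$. It is the ramification index of $X'\to X$ along the corresponding curve $D_i'$. By the projection formula, the degree $d_i'$ of this cusp satisfies
\begin{equation}\label{width}
w\,d_i'=d_i\deg(D_i'\to D_i)=d_i\,[\Delta:\Delta']/w.
\end{equation}

Suppose now that $\Gamma$ is torsion-free. Proportionality \cite{Mum}, applied on a neat cover, gives $(K_X+D)^2=3e$ and $(K_X+D)\cdot D_i=0$. Hence $K_X^2=3e-\sum d_i$. A point stabilizer of order $r>1$ in $\overline\Delta$ is generated by $(z,q)\mapsto(\zeta z,\zeta'q)$ in suitable coordinates, with $\zeta$ of order $r$. It acts freely where $q\ne0$, so $\zeta'$ also has order $r$, and thus $\zeta'=\zeta^{\pm1}$. The singularities of $X$ are therefore of type $\frac1r(1,\pm1)$.

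\begin{lemma}\label{noether}
Let $\Gamma$ be torsion-free with no cusp of order four. Then
\begin{equation}\label{chi}
12\chi(\oo_X)=4e-\sum d_i+\sum\nu_i,
\end{equation}
where the possible values of $m$, $d$ and $\nu$ for a cusp are:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|ccc|ccc}
m&1&2&3&3&3&6&6&6\\ \hline
d\bmod\zz&0&0&0&\frac13&\frac23&0&\frac13&\frac23\\ \hline
\nu&0&6&4\text{ or }8&\frac{20}3&\frac{16}3&2\text{ or }10&\frac{26}3&\frac{10}3
\end{array}
\]
\end{lemma}

\begin{proof}
Apply Noether's formula to the minimal resolution $Y$ of $X$. We have $e(D_i)=\sum(1-\frac1r)$, summed over the singular points on $D_i$. Resolving a point of type $\frac1r(1,1)$ adds one curve and lowers $K^2$ by $(r-2)^2/r$. Resolving a point of type $\frac1r(1,-1)$ adds $r-1$ curves and does not change $K^2$. So \eqref{chi} holds with $\nu_i$ a sum over the singular points on $D_i$, in which the types
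\[
\tfrac12(1,1),\quad \tfrac13(1,1),\quad \tfrac13(1,-1),\quad \tfrac16(1,1),\quad \tfrac16(1,-1)
\]
contribute $\frac32$, $\frac43$, $\frac83$, $-\frac56$, $\frac{35}6$, respectively. A point of type $\frac1r(1,1)$ lowers the self-intersection of the proper transform of $D_i$ by $\frac1r$, and a point of type $\frac1r(1,-1)$ lowers it by $1-\frac1r$. Hence $d_i+\sum\pm\frac1r\in\zz$. For $m=2,3,6$ the values of $r$ are $(2,2,2,2)$, $(3,3,3)$, $(2,3,6)$. Running through the signs gives the table.
\end{proof}

\begin{corollary}\label{congruence}
In the situation of Lemma \ref{noether}, let $n_{ev}$ be the number of cusps of even order. Then $\sum d_i$ is an integer, and $\sum d_i\equiv2n_{ev}\pmod4$. If every cusp has order one, then $\sum d_i\le4e$.
\end{corollary}

\begin{proof}
The table shows that $3d_i\in\zz$ and $\nu_i\equiv-d_i\pmod{\zz}$. By \eqref{chi} we get $2\sum d_i\in\zz$, so $\sum d_i\in\zz$. Next, $3\nu_i$ is $0$ modulo $4$ for odd $m$, and $2$ modulo $4$ for even $m$. Multiplying \eqref{chi} by $3$ gives the congruence. Finally, suppose that all cusps have order one and $\sum d_i>4e$. Then $\chi(\oo_X)<0$, so $X$ is birationally ruled over a curve of genus at least two \cite[Ch.\ VI]{Bar}. Such a surface contains no elliptic curve, whereas each $D_i$ is one.
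\end{proof}

\section{Arithmeticity}\label{arith}

In this section we prove the following.

\begin{proposition}\label{arithmetic}
A torsion-free nonuniform lattice $\Gamma<\PU(2,1)$ with $e\le2$ is arithmetic.
\end{proposition}

The traces of $\Gamma$ in the adjoint representation are algebraic integers. This is \cite[Thm.\ 1.3.1]{BU}, which rests on \cite{EG}. If these traces are all rational, then $\Gamma$ is arithmetic by the Mostow--Vinberg criterion \cite[\S2.3]{BU}. So suppose that some $\sigma\in\mathrm{Aut}(\cc)$ moves one of them, and let $\rho:\Gamma\to\mathrm{PGL}_3(\cc)$ be obtained by applying $\sigma$ to matrix entries.

Choose a neat normal subgroup of finite index in the preimage of $\Gamma$ in $\SU(2,1)$, and identify it with its image $\Gamma_1<\Gamma$. Let $(X_1,D^{(1)})$ be the smooth toroidal compactification of $M_1=\bb/\Gamma_1$. Then $\rho$ gives an irreducible local system $V$ of rank three on $M_1$, with unipotent monodromy at the cusps. It is rigid, because $H^1(\Gamma_1,\mathrm{Ad})=0$ \cite{GR} and this vanishing is Galois invariant. We use two standard facts.

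\begin{fact}\label{vhs}
Being irreducible and rigid, $V$ underlies a polarized complex variation of Hodge structure \textup{(\cite{Sim}, \cite[Thm.\ 10.5]{Moc})}. The Hodge filtration is unique up to a shift of indices \textup{\cite[Prop.\ 1.13]{Del}}.
\end{fact}

Let $\Phi:\bb\to\mathcal D$ be the period map. By uniqueness it is $\rho$-equivariant for the whole group $\Gamma$. At a cusp of $\Gamma_1$, with stabilizer $\Delta$ and vertical generator $T$, put $N=\log\rho(T)\neq0$.

\begin{fact}[Nilpotent orbit theorem \cite{Sch, Den}]\label{orbit}
The map $\Psi(z,q)=\exp(-sN)\Phi(z,s)$ to the flag variety containing $\mathcal D$ extends holomorphically across $q=0$. Moreover, $\exp(sN)\Psi(z,0)\in\mathcal D$ for $\im s$ large.
\end{fact}

\begin{lemma}\label{ball}
The map $\Phi$ has rank two at some point. After possibly replacing $V$ by its dual, the Hodge numbers are $(1,2)$ and $\mathcal D$ is a ball of lines in $\cc^3$.
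\end{lemma}

\begin{proof}
The vector field $N$ does not vanish at $\Psi(z,0)$. Otherwise this point would lie in $\mathcal D$ by Fact \ref{orbit}, and the unipotent element $\rho(T)\neq1$ would lie in its compact stabilizer.

Suppose that $\Phi$ has rank at most one everywhere. Then $\partial_z\Psi$ and $N\Psi+2\pi iq\,\partial_q\Psi$ are proportional. Setting $q=0$, we see that all the points $\Psi(z,0)$ lie in a single orbit $O\cong\cc$ of $\exp(\cc N)$. By equivariance, $\rho(\Delta)$ preserves $O$. It commutes with $\exp(\cc N)$, so it acts on $O$ by translations, and commutators act trivially. This is absurd, since a nonzero power of $T$ is a commutator in $\Delta$.

Irreducibility leaves the Hodge numbers $(3)$, $(1,1,1)$, $(1,2)$ and $(2,1)$. In the first case $\Phi$ is constant. In the second it is tangent to the contact distribution of the three-dimensional flag variety, and so has rank at most one. The last two cases are exchanged by duality.
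\end{proof}

The group $\rho(\Delta)$ is unipotent and nonabelian. We can therefore choose Siegel coordinates $(Z,S)$ on $\mathcal D$ in which it consists of Heisenberg translations, and $\rho(T)$ is $S\mapsto S+t$ for some real $t\neq0$. Write $\Phi=(Z,S)$.

\begin{lemma}\label{cusp}
We have $t>0$, and the functions $Z$ and $S-ts$ of $(z,q)$ extend holomorphically across $q=0$. The Jacobian $\partial(Z,S)/\partial(z,s)$ is invertible along $q=0$.
\end{lemma}

\begin{proof}
Fix $z$. The function $\exp(2\pi iS/|t|)$ is bounded and nonvanishing on a punctured $q$-disk, with winding number $t/|t|$. Hence $t>0$ and the function has a simple zero at $q=0$, so $S-ts$ extends. Then $|Z|^2<\im S=O(-\log|q|)$, so $Z$ extends too.

Let $Z_0(z)$ be the restriction of $Z$ to $q=0$. Equivariance gives $Z_0(z+\lambda)=Z_0(z)+\lambda'$ for $\lambda$ in a lattice of $\cc$. The constants $\lambda'$ are not all zero, since $\rho(\Delta)$ is nonabelian. So the derivative of $Z_0$ is a constant $\alpha\neq0$. Along $q=0$ we have $\partial_sZ=0$ and $\partial_sS=t$, and the Jacobian determinant is $\alpha t$.
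\end{proof}

\begin{proof}[Proof of Proposition \ref{arithmetic}]
The bundle $\Phi^*T_{\mathcal D}$ descends to a bundle $\mathcal E$ on $M$. Let $\overline V$ be the canonical extension of $V$ to $X_1$, and let $F\subset\overline V$ be the extended Hodge line bundle. The pullback of $\mathcal E$ to $M_1$ extends to $\mathcal E_1=\mathrm{Hom}(F,\overline V/F)$, which has the local frame $\partial_Z,\partial_S$ along the boundary. By Lemma \ref{cusp},
\[
d\Phi:T_{X_1}(-\log D^{(1)})\longrightarrow\mathcal E_1
\]
is an isomorphism near $D^{(1)}$. In particular the divisor $R$ of $\det d\Phi$ on $M$ is compact.

The rational Chern classes of $\overline V$ vanish, as its residues are nilpotent \cite[App.\ B]{EV}. So $c_1(\mathcal E_1)=-3F$ and $c_2(\mathcal E_1)=3F^2$. Put $L=K_X+D$ and $n=[\Gamma:\Gamma_1]$. Then $L-R$ pulls back to the class $3F$, and
\[
e':=\tfrac13(L-R)^2=c_2(\mathcal E_1)/n.
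\]

We claim that $e'$ is an integer. The vector field $\partial_s$ is invariant under the full cusp stabilizer in $\Gamma$. So $d\Phi(\partial_s)$ gives a section of $\mathcal E$ near the cusps of $M$, and the pullback of this section to $\mathcal E_1$ has no zeros near $D^{(1)}$. Extend it to a smooth section over $M$ with finitely many transverse zeros. Then $c_2(\mathcal E_1)$ is $n$ times the signed number of zeros, which proves the claim.

Next we claim that $0<e'<e$. Let $\eta$ denote the Chern form of the canonical bundle of a ball with its invariant metric. A local generator of $F$ has squared norm $\im S-|Z|^2$, which is $t\im s$ plus a smooth function of $(z,q)$. This metric is good in the sense of Mumford, so \cite[Thm.\ 1.4]{Mum} gives
\[
L^2=\int_M\eta^2,\qquad L\cdot(L-R)=\int_M\eta\wedge\Phi^*\eta,\qquad (L-R)^2=\int_M\Phi^*\eta^2 .
\]
These numbers are positive by Lemma \ref{ball}. By the Schwarz lemma $\Phi^*\eta^2\le\eta^2$, and equality at one point forces $\Phi$ to be an isomorphism. In that case $\rho$ would have the same adjoint traces as the inclusion of $\Gamma$, contrary to the choice of $\sigma$. This proves the second claim.

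The two claims exclude $e=1$. If $e=2$, then $L^2=6$ and $(L-R)^2=3$. The Hodge index theorem gives $L\cdot(L-R)\ge\sqrt{18}$, so $L\cdot R<2$. Now $R\ne0$, and $L$ has positive integral degree on every compact curve in $M$. Hence $R$ is reduced and irreducible, with $K_X\cdot R=L\cdot R=1$ and $R^2=-1$. It therefore has arithmetic genus one, which contradicts the hyperbolicity of $M$.
\end{proof}

\section{Hirzebruch's Example and the Two Minimal Orbifolds}\label{orbifolds}

The two lattices in this section are well known \cite{Hol, Par, Sto}. We derive what we need about them from one picture.

\subsection{The arrangement}

Let $\omega=\exp(2\pi i/3)$, $\oo=\zz[\omega]$ and $\theta=1-\omega$, and write $\mu_n$ for the group of $n$th roots of unity. Put
\[
\Lambda=\{(x,y)\in\oo^2 : x\equiv y\bmod\theta\},\qquad v_0=(\theta,0),\qquad v_k=(1,\omega^k)\quad(k=1,2,3).
\]
Any two of the $v_k$ form an $\oo$-basis of $\Lambda$. Let $\arr$ be the arrangement of all lines $\lambda+\cc v_k$ with $\lambda\in\Lambda$ and $0\le k\le3$. Its crossing points are the points of $\Lambda$, and four lines pass through each. Let $\widehat{\cc}^2$ be the blowup of $\cc^2$ along $\Lambda$, and let $U\subset\widehat{\cc}^2$ be the complement of the proper transform of $\arr$. Then $U/\Lambda$ is Hirzebruch's ball quotient \cite{Hir, Hol}. It has Euler number one, toroidal compactification $\widehat{\cc}^2/\Lambda$, and four cusps of degree one.

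Let $G$ be the group of $\oo$-linear automorphisms of $\Lambda$ that preserve $\arr$. The four directions form an equianharmonic quadruple, whose projective symmetry group is $A_4$. The map $G\to A_4$ is onto, since $G$ contains $\diag(1,\omega)$ and the element
\begin{equation}\label{swap}
v_3\mapsto v_0,\qquad v_0\mapsto-\omega v_3 .
\end{equation}
Its kernel is $\mu_6$, so $|G|=72$. The stabilizer of the direction $v_0$ is
\[
G_0=\{\pm\diag(\omega^a,\omega^b)\}.
\]
The group $W=\Lambda\rtimes G$ acts on $U$, and the universal cover of $U$ is $\bb$. For $\Pi<W$, let $\Gamma(\Pi)<\PU(2,1)$ be the group of all lifts of elements of $\Pi$. We put $\Gamma_S=\Gamma(W)$ and $\Gamma_U=\Gamma(\{1\})=\pi_1(U)$.

\begin{lemma}\label{gammaS}
The lattice $\Gamma_S$ has Euler number $\frac1{72}$. It has one cusp, which has degree $\frac12$ and whose stabilizer contains a complex reflection of order six. If $T$ is the vertical generator at this cusp, then $\Gamma_U$ is generated by the conjugates of $T^3$.
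\end{lemma}

\begin{proof}
The group $W$ is transitive on the lines of $\arr$. The pointwise stabilizer of the line $y=0$ is generated by $\diag(1,\omega)$, and is the image of $\langle T\rangle$. So a cusp of $U/\Lambda$ has width $3$ and index $18$, and \eqref{width} gives the degree. The scalar $-\omega$ fixes an exceptional curve pointwise, and lifts to the required reflection. Since $\widehat{\cc}^2$ is simply connected, $\pi_1(U)$ is generated by the meridians of the lines. These are the conjugates of $T^{3}$.
\end{proof}

\subsection{The Picard lattice}

The group $W_1=(\theta\oo\rtimes\mu_3)^2$ has index $24$ in $W$, and is normal of index $6$ in $W_0=\Lambda\rtimes G_0$. The quotient of $\cc$ by $\theta\oo\rtimes\mu_3$ is $\pp^1$, with three branch points of order three, namely the images of $\oo$. Hence $P=\widehat{\cc}^2/W_1$ is $\pp^1\times\pp^1$ blown up at three points of the diagonal.

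The boundary of $P$ consists of the proper transforms $E_1,E_2,E_3$ of three horizontal fibers and the proper transform $E_4$ of the diagonal. These are disjoint $(-1)$-curves, and contracting them gives $\pp^2$. The three exceptional curves and the three vertical fibers through the blown up points become the six lines $\ell_{ij}$ that join $E_i$ to $E_j$. The map $U\to P\smallsetminus\bigcup E_i$ is branched to order three along the $\ell_{ij}$, and nowhere else. So the symmetric group $S_4<\mathrm{PGL}_3(\cc)$ acts on the orbifold $U/W_1$. Let $\Gamma_P$ be the group of all lifts of its elements to $\bb$, so that $\Gamma_P/\Gamma(W_1)=S_4$.

\begin{lemma}\label{gammaP}
The lattice $\Gamma_P$ has Euler number $\frac1{72}$. It has one cusp, which has degree $\frac16$ and whose stabilizer contains a complex reflection of order six. A subgroup of $\Gamma_P$ whose image in $S_4$ fixes some $E_i$ is conjugate into $\Gamma_S$.
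\end{lemma}

\begin{proof}
The group $\Gamma(W_1)$ has index $24$ in both $\Gamma_S$ and $\Gamma_P$. The stabilizer $S_3$ of $E_i$ acts faithfully on $E_i$. So this cusp has width one and index six, and \eqref{width} gives the degree. The transposition $(kl)$ fixes $\ell_{ij}$ pointwise, so $\ell_{ij}$ lifts to mirrors of order six. Finally, $W_0/W_1$ has order six, acts faithfully on $P$, and preserves both $\bigcup E_i$ and $E_4$. It is therefore the stabilizer of $E_4$ in $S_4$, and its preimage in $\Gamma_P$ is $\Gamma(W_0)<\Gamma_S$.
\end{proof}

\subsection{Initial reductions}

By \cite[Thm.\ 1.1]{Sto}, the least Euler number of a nonuniform arithmetic lattice is $\frac1{72}$. It is attained by exactly two orbifolds, those of the Eisenstein--Picard modular group and its sister. The lattices $\Gamma_P$ and $\Gamma_S$ are arithmetic by Proposition \ref{arithmetic}, and their cusps have different degrees. So they are these two lattices, and they are maximal. Both orbifolds are preserved by complex conjugation of $(x,y)$, so each gives a single conjugacy class in $\PU(2,1)$.

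For $e=1$ the next statement is \cite[Thm.\ 1.2]{Sto}, and our proof follows the same lines.

\begin{proposition}\label{reduction}
A torsion-free nonuniform arithmetic lattice $\Gamma$ with $e\le2$ is conjugate into $\Gamma_P$ or $\Gamma_S$.
\end{proposition}

\begin{proof}
We recall the following from \cite[\S\S3--4]{Sto}, which is based on \cite{Pra, BP, PY}. There is an imaginary quadratic field $k$, of discriminant $-D_k$, such that $\Gamma$ lies in the normalizer $\overline\Gamma<\PU(2,1)$ of a group $\mathcal G(\qq)\cap\prod_p\mathcal P_p$. Here $\mathcal G=\SU(\beta)$, where $\beta$ may be any hermitian form of signature $(2,1)$ on $k^3$. Each $\mathcal P_p$ is a maximal parahoric subgroup or, when $p$ splits, possibly an Iwahori subgroup. The index of this group in its normalizer in $\SU(2,1)$ is a power of three. It is at most $3^{1+j}h_3$, where $j$ is the number of Iwahori factors and $h_3$ is the $3$-part of the class number $h_k$. By Prasad's formula, $e(\overline\Gamma)$ is then an integer multiple of
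\[
\epsilon=\epsilon_k\prod_p\lambda_p,\qquad \epsilon_k=\frac{|L_k(-2)|}{16h_3}=\frac{D_k^{5/2}L_k(3)}{32\pi^3h_3}.
\]
Here $L_k$ is the Dirichlet $L$-function of $k$. The factor $\lambda_p$ is $\frac13(p+1)(p^2+p+1)$ if $\mathcal P_p$ is Iwahori, $p^2-p+1$ if $p$ is inert and $\mathcal P_p$ is not hyperspecial, and $1$ otherwise. Since $\Gamma$ is torsion-free, \emph{$2/\epsilon$ is an integer divisible by the order of every finite subgroup of $\overline\Gamma$}.

In particular $\epsilon_k\le2$. We have $L_k(3)\ge\zeta(6)/\zeta(3)>0.84$, so $D_k^{5/2}<2363\,h_3$. The bound $h_k\le\frac1\pi\sqrt{D_k}(\log D_k+2)$ for $D_k>4$ gives $D_k\le68$. In this range $h_3=1$, except that $h_3=3$ for $D_k=23,31,59$. The remaining fields, with the values of $L_k(-2)$ taken from \cite[\S3]{PY}, are
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccccc}
D_k&3&4&7&8&11&15&19&20&23&31\\ \hline
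\epsilon_k&\frac1{72}&\frac1{32}&\frac17&\frac3{16}&\frac38&1&\frac{11}8&\frac{15}8&1&2
\end{array}
\]
The numbers $p^2\pm p+1$ are not divisible by $2$, $5$ or $9$. So every $\lambda_p\ne1$ has a prime factor at least $7$ in its numerator, apart from $\lambda_2=3$ when $2$ is inert. Integrality leaves the following pairs $(D_k,2/\epsilon)$:
\[
(3,144),\ (3,48),\ (4,64),\ (7,14),\ (7,2),\ (15,2),\ (23,2),\ (31,1).
\]
An Iwahori factor can occur only for $D_k=7$ and $p=2$. The first pair gives $\Gamma_P$ and $\Gamma_S$. Both lattices with the pair $(4,64)$ contain an element of order three \cite[\S5.3]{Sto}, so this pair is impossible. We exclude the others by finding finite subgroups too.

Let $A$ be a finite group of isometries of $(k^3,\beta)$ that preserves a nonisotropic line. Suppose that for every $p$ it normalizes $g_p\mathcal P_pg_p^{-1}$ for some $g_p\in\mathrm U(\beta)(\qq_p)$. Then $\overline\Gamma$ contains a conjugate of the image of $A$. Indeed, we may take $g_p=1$ for almost all $p$. The unitary maps that rescale the line and fix its orthogonal complement commute with $A$, so we may also assume $\det g_p=1$. Strong approximation then replaces $(g_p)$ by an element of $\mathcal G(\qq)$.

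Now $D_k$ is odd. At a ramified prime there are two classes of maximal parahoric subgroups, which we call orthogonal and symplectic after their reductive quotients. Let $c$ be the product of the inert primes at which $\mathcal P_p$ is not hyperspecial, and consider
\[
\beta_1=\diag(1,-1,c),\qquad \beta_2=\begin{pmatrix}0&\sqrt{-D_k}\\-\sqrt{-D_k}&0\end{pmatrix}\oplus(c).
\]
For both forms the lattice $\oo_k^3$ has the required type at the inert primes. At the ramified primes it is orthogonal for $\beta_1$ and symplectic for $\beta_2$. Its isometries include the diagonal matrices of units for $\beta_1$, and $\mathrm{SL}_2(\zz)$ for $\beta_2$. Note also that a $p$-group that fixes a vertex of the building at $p$ fixes a chamber, and so normalizes parahoric subgroups of every type at $p$.

For $D_k=3$, the form $\beta_1$ gives $(\zz/3\zz)^2<\overline\Gamma$, and $9\nmid48$. For $D_k=7,23,31$ there is one ramified prime. According to its type, $\beta_1$ gives $(\zz/2\zz)^2$ or $\beta_2$ gives $\zz/4\zz$, and $4\nmid2/\epsilon$. Let $D_k=15$. If both ramified primes are orthogonal, use $(\zz/2\zz)^2$. If $5$ is symplectic, use $\zz/3\zz<\mathrm{SL}_2(\zz)$. If $3$ is symplectic, use $\zz/4\zz<\mathrm{SL}_2(\zz)$, which lies in a split torus over $\qq_5$ and so fixes an apartment at $5$. In each case the order exceeds $2/\epsilon=2$.
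\end{proof}

Let $\Gamma$ be a torsion-free subgroup of finite index in $\Gamma_P$ or $\Gamma_S$. Its cusps have order dividing six, so Lemma \ref{noether} and Corollary \ref{congruence} apply. The reflection of order six generates a group that acts freely on the cosets of $\Gamma$. So the index $[\Delta:\Delta']$ of a cusp of $\Gamma$ equals $6u$ for an integer $u$, which we call the \emph{weight} of the cusp. By \eqref{width},
\begin{equation}\label{weights}
\sum u_i=12e,\qquad d_i=\frac{u_i}{w_i^2}\ \text{ in }\Gamma_P,\qquad d_i=\frac{3u_i}{w_i^2}\ \text{ in }\Gamma_S.
\end{equation}

We call a torsion-free lattice \emph{small} if $e=1$, or if $e=2$ and all its cusps have order one. In the second case Corollary \ref{congruence} and \eqref{chi} give $\sum d_i\le8$ and $\sum d_i\equiv8\pmod{12}$, so $\sum d_i=8$.

\section{The Picard Case}\label{picard}

In this section $\Gamma$ is a small subgroup of $\Gamma_P$. We will show that it is conjugate into $\Gamma_S$. Let $\delta_w$ be the sum of the degrees of its cusps of width $w$.

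We first pass to a cover with no rotations. The pencil of conics $P\to\pp^1$ has the $E_i$ as sections, and has three singular fibers $\ell_{ij}+\ell_{kl}$. Let $B$ be the elliptic curve that is the cyclic triple cover of $\pp^1$ branched at the three critical values. The normalization of $P\times_{\pp^1}B$ is the toroidal compactification for a subgroup $\Gamma_B$ of index three in $\Gamma(W_1)$. This subgroup is normal in $\Gamma_P$, because the construction is $S_4$-invariant. Its cusps have width one, and they have order one since the boundary curves are copies of $B$.

Put $\Gamma'=\Gamma\cap\Gamma_B$ and $n=[\Gamma:\Gamma']$. Then $\Gamma'$ has a smooth toroidal compactification $X'$, which maps onto $B$. Its Euler number is $ne$. Since $\Gamma_B$ contains every vertical translation of $\Gamma_P$, widths do not change in passing to $\Gamma'$. So the cusps of $\Gamma'$ of width $w$ have total degree $n\delta_w$.

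\begin{lemma}\label{picardwidths}
Every cusp of $\Gamma$ has width $1$ or $3$. Moreover $\delta_1=3e$ and $\delta_3=e$.
\end{lemma}

\begin{proof}
Let $e=1$. Corollary \ref{congruence}, applied to $\Gamma$ and to $\Gamma'$, shows that $\sum d_i$ is an even integer and is at most $4$. Since $3d_i\in\zz$, we have $w_i^2\mid3u_i$ with $u_i\le12$, and so $w_i\in\{1,2,3,6\}$. A cusp of width six would have weight $12$, and then $\sum d_i=\frac13$, which is impossible. Cusps of width one or two have integral degree, so $\delta_1,\delta_2,\delta_3$ are all integers. By \eqref{weights},
\[
3\delta_2+8\delta_3=12-\sum d_i\in\{8,10\}.
\]
The only solution is $\delta_2=0$ and $\delta_3=1$, which gives $\delta_1=3$.

If $e=2$, then all degrees are integers and $\sum d_i(w_i^2-1)=24-8$. So $3\delta_2+8\delta_3+15\delta_4=16$ and no larger width occurs. The only solution is $\delta_3=2$, with $\delta_1=6$.
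\end{proof}

Let $\pi:X'\to P$ be the natural map. It has degree $3ne$, since $e(\Gamma(W_1))=\frac13$.

\begin{lemma}\label{kodaira}
The surface $X'$ is a blowup of an Abelian or bielliptic surface $Y$. Every smooth rational curve in $X'$ meets the boundary curves of width one in exactly three points, and these three points lie over the same $E_i$.
\end{lemma}

\begin{proof}
By \eqref{width}, a boundary curve of width $w$ and degree $d$ has degree $wd$ over some $E_i$. The preimage of a smooth conic is branched only over its four points on the $E_i$. Its Euler number is therefore
\[
-2\cdot3ne+n(\delta_1+3\delta_3)=0.
\]
So the Stein factorization $X'\to B'$ of $X'\to B$ is an elliptic fibration, whose singular fibers lie over the lines $\ell_{ij}$. The boundary curves dominate $B'$, and $B'$ dominates $B$. Hence $B'$ is elliptic and the boundary curves are \'etale over it, so there are no multiple fibers. Also $\chi(\oo_{X'})=0$ by \eqref{chi}. The canonical bundle formula \cite[\S V.12]{Bar} shows that the relatively minimal model $Y$ has numerically trivial canonical class. Thus $Y$ is Abelian or bielliptic.

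A smooth rational curve $C\subset X'$ lies in a singular fiber, so it covers some $\ell_{ij}$, say with degree $r$. Locally $\pi$ has the form $(a,b)\mapsto(a^3,b)$ over a general point of $\ell_{ij}$. It has the form $(a,b)\mapsto(a^3,b^3)$ over $\ell_{ij}\cap\ell_{kl}$, and $(z,q)\mapsto(z^3,q^w)$ at a cusp of width $w$. So $C\to\ell_{ij}$ is branched over at most three points. Above them it has ramification index three, except at the points where $C$ meets a boundary curve of width one. Let $a_i$ and $a_j$ count these exceptional points over $E_i$ and $E_j$. Then $r$, $a_i$ and $a_j$ are divisible by three, and the Hurwitz formula reads
\[
-2=-2r+\tfrac23(3r-a_i-a_j).
\]
Hence $\{a_i,a_j\}=\{0,3\}$.
\end{proof}

\begin{proposition}\label{intoS}
A small subgroup $\Gamma$ of $\Gamma_P$ is conjugate into $\Gamma_S$.
\end{proposition}

\begin{proof}
The images in $Y$ of the boundary curves are normalized by elliptic curves, so they lift to affine lines in the universal cover $\cc^2$ of $Y$. Every crossing point must be blown up in $X'$, and one blowup separates the lines through it. There are no further blowups, since the last one would create a rational curve meeting the boundary at most once. There is at least one crossing point, because $e(X')>0$.

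Label each line of width one by the curve $E_i$ over which it lies. By Lemma \ref{kodaira}, exactly three lines of width one pass through each crossing point, and they have the same label. Fix one such triple. Any other line of width one meets a line of the triple, and so has that label too. Thus all cusps of $\Gamma'$ of width one lie over a single $E_i$. The group $\Gamma$ normalizes $\Gamma'$ and permutes these cusps, so its image in $S_4$ fixes $E_i$. Now apply Lemma \ref{gammaP}.
\end{proof}

\section{The Sister Case}\label{sister}

Now let $\Gamma$ be a small subgroup of $\Gamma_S$. Widths and weights are taken relative to $\Gamma_S$, and $\Delta$ and $T$ refer to the cusp of $\Gamma_S$ given by the line $y=0$. We need one local and one global restriction on the cusps of $\Gamma$.

\begin{lemma}\label{local}
If a cusp of $\Gamma$ has order $m\in\{3,6\}$, width $w$ and weight $u$, then $m\mid w$. Moreover $mu/w$ is a norm from $\oo$, so it is neither $2$ nor $8$.
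\end{lemma}

\begin{proof}
The group $\overline\Delta$ acts on the line $y=0$ as $\theta\oo\rtimes\mu_6$, and its rotations of order $3$ or $6$ are centered at the points $a\in\oo$. If $\theta\mid a$, the stabilizer of $a$ is generated by the scalar $-\omega$ centered at $(a,0)$. Otherwise it is generated by $(x,y)\mapsto(a+\omega(x-a),y)$. Each of these maps fixes pointwise a curve in $\widehat{\cc}^2$ transverse to the boundary, so it acts trivially on the normal coordinate $q$. On the other hand, by \S\ref{prelim} a rotation of order $m$ in the cusp group of $\Gamma$ multiplies $q^{1/w}$ by a primitive $m$th root of unity. Hence $m\mid w$.

The crystallographic group of the cusp has index $6u/w$ in $\overline\Delta$. So its translation lattice has index $mu/w$ in $\theta\oo$. This lattice is stable under $\omega$, hence it is an ideal.
\end{proof}

The punctured exceptional curves in $U$ are components of fixed loci of isometries, so they lift to disjoint totally geodesic disks in $\bb$. Let $\Sigma<\Gamma_S$ be the stabilizer of such a disk with a boundary point at the cusp. It acts on the disk with kernel $\mu_6<\Delta$. The quotient of the disk is the quotient of a four-punctured sphere by $A_4$, which has signature $(2,3,\infty)$. So $\Sigma/\mu_6\cong\mathrm{PSL}_2(\zz)$, and $T$ maps to a primitive parabolic element. This group acts on
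\[
\Omega=\Gamma\backslash\Gamma_S/\mu_6 .
\]
A cusp of $\Gamma$ of width $w$ and weight $u$ corresponds to a $T$-invariant subset of $\Omega$ with $u$ elements, on which $T^w$ acts trivially. These subsets partition $\Omega$.

\begin{lemma}\label{cycles}
Let $e=1$. Suppose that $T$ has a cycle of odd length on $\Omega$ and no cycle of length four. Then it has at most four cycles.
\end{lemma}

\begin{proof}
The set $\Omega$ has $12$ elements, and their stabilizers in $\mathrm{PSL}_2(\zz)$ are torsion-free. So there is one orbit, or there are two orbits of size six. A torsion-free subgroup of index six in $\mathrm{PSL}_2(\zz)$ has cusp widths $(6)$, $(2,2,2)$ or $(4,1,1)$, corresponding to the three trivalent ribbon graphs with two vertices. The hypotheses therefore exclude two orbits. A torsion-free subgroup of index $12$ gives a connected curve of Euler number $-2$, which has at most four punctures.
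\end{proof}

\begin{proposition}\label{containsU}
Every cusp of a small subgroup $\Gamma<\Gamma_S$ has width dividing three. Consequently $\Gamma=\Gamma(\Pi)$ for a subgroup $\Pi<W$ acting freely on $U$.
\end{proposition}

\begin{proof}
The second statement follows from the first, since then $\Gamma_U<\Gamma$ by Lemma \ref{gammaS}. We use throughout that a cusp of nonintegral degree has order $3$ or $6$.

Let $e=1$. If $3\nmid w$, then $m\le2$ by Lemma \ref{local}. So $d=3u/w^2$ is an integer and $w^2\mid u$. If $3\mid w$, then $3d\in\zz$ gives $(w/3)^2\mid u$. As $u\le12$, the possible widths are $1,2,3,6,9$. Write the total weights of the cusps of these widths as $a_1$, $4a_2$, $a_3$, $4a_6$, $9a_9$, with all $a_w\in\zz_{\ge0}$. Then
\[
a_1+a_3+4(a_2+a_6)+9a_9=12,\qquad \sum d_i=3a_1+3a_2+\tfrac13(a_3+a_6+a_9).
\]
These equations give $3\sum d_i\equiv a_2+a_6\pmod4$. By Corollary \ref{congruence},
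\begin{equation}\label{twocong}
a_3+a_6+a_9\equiv0\pmod3,\qquad a_2+a_6\equiv2n_{ev}\pmod4.
\end{equation}
We must exclude two cases.

\smallskip
\noindent\emph{The case $a_9=1$.} Here $a_2=a_6=0$, $a_3=2$ and $a_1=1$. The cusps of widths $3$ and $9$ have nonintegral degree, so they have order three. By Lemma \ref{local}, a cusp of width three cannot have weight two. So there are three cusps of order three and degree $\frac13$. The only other cusp has width one, degree three and order at most two. Then \eqref{chi} gives
\[
12\chi(\oo_X)=4-4+3\cdot\tfrac{20}3+\nu,\qquad \nu\in\{0,6\}.
\]
This is $20$ or $26$, which is impossible.

\smallskip
\noindent\emph{The case $a_2+a_6=2$.} Here $a_9=0$, $a_1+a_3=4$, and $n_{ev}$ is odd. By Lemma \ref{cycles}, $T$ has at most four cycles on $\Omega$. The cusps of widths one and three account for at least two cycles. Those of width two account for at least $2a_2$, and a cusp of width six accounts for at least one. Hence $a_2=0$ and $a_6=2$. By \eqref{twocong}, $(a_1,a_3)$ is $(3,1)$ or $(0,4)$. The first choice gives at least five cycles. So $a_1=0$, $a_3=4$ and $\sum d_i=2$.

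By Lemma \ref{local} there are two possibilities for the cusps of width six. Either there is one, with $u=8$, $d=\frac23$ and $m=3$, or there are two, each with $u=4$, $d=\frac13$ and $m=6$. They contribute $\frac{16}3$ or $\frac{52}3$ to $\sum\nu_i$, and an even number to $n_{ev}$. So some cusp of width three has even order. Its order must be two, so its degree is an integer and its weight is three. The last cusp then has $u=1$, $d=\frac13$ and $m=3$. Now \eqref{chi} gives
\[
12\chi(\oo_X)=4-2+6+\tfrac{20}3+\nu,\qquad \nu\in\{\tfrac{16}3,\tfrac{52}3\}.
\]
This is $20$ or $32$, which is again impossible.

\smallskip
Finally let $e=2$. All degrees are integers, with $\sum d_i=8$ and $\sum d_iw_i^2=72$. By \eqref{weights}, $3\mid d_i$ whenever $3\nmid w_i$. So the possible widths are $1,2,3,4,6$. Let the cusps of widths $1,2,4,6$ have total degrees $3b_1,3b_2,3b_4,b_6$. Then $b_1+b_2+b_4\le2$, and $\sum d_i(w_i^2-9)=0$ becomes
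\[
8b_1+5b_2=7b_4+9b_6.
\]
The only such solution is zero, so every width is three.
\end{proof}

\section{The Classification of the Crystallographic Groups}\label{groups}

It remains to list the subgroups $\Pi<W$ for which $\Gamma(\Pi)$ is small.

\begin{lemma}\label{free}
A subgroup $\Pi<W$ acts freely on $U$ if and only if every fixed point in $\cc^2$ of a nontrivial element of $\Pi$ lies on exactly one line of $\arr$. In that case $\Pi$ is conjugate into $W_0$. If moreover $\Pi$ has finite index, then $e(U/\Pi)$ is the number of its orbits on $\Lambda$.
\end{lemma}

\begin{proof}
An element that fixes a point of $\Lambda$ acts on the exceptional curve through $A_4$, so it fixes a point other than the four punctures. This gives the criterion. An element of $G$ that maps to an involution of $A_4$ is conjugate to a multiple of \eqref{swap} by $\mu_6$, so its square is a scalar $-\omega^k$. An affine map with this linear part has a fixed point and preserves none of the four directions, so it is not in $\Pi$. The image of $\Pi$ in $A_4$ thus has order one or three, and fixes a direction. The last statement holds because $\Pi$ acts freely on $\Lambda=W/G$ and $e(U/\Pi)=[W:\Pi]/72$.
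\end{proof}

\begin{lemma}\label{distinct}
Let $\Pi,\Pi'<W$ have finite index and act freely on $U$. Then $U/\Pi$ and $U/\Pi'$ are biholomorphic if and only if $\Pi$ and $\Pi'$ are conjugate in $W$.
\end{lemma}

\begin{proof}
The image of $T$ in $W$ has order three and fixes a point of $\Lambda$, so no conjugate of it lies in $\Pi$. By Lemma \ref{gammaS}, the vertical translations in $\Gamma(\Pi)$ generate $\Gamma_U$, and the same holds for $\Pi'$. An element of $\PU(2,1)$ that conjugates $\Gamma(\Pi)$ to $\Gamma(\Pi')$ therefore normalizes $\Gamma_U$. Being a nontrivial normal subgroup of a lattice, $\Gamma_U$ is Zariski dense, so its normalizer is discrete. This normalizer contains the maximal lattice $\Gamma_S$, and hence equals it. The converse is clear.
\end{proof}

From now on $\Pi<W_0$ acts freely on $U$. We write $\Lambda_0=\Pi\cap\Lambda$, and we let $H<G_0$ be the group of linear parts of $\Pi$. If $H$ is not scalar, then it fixes only one of the four directions, so its normalizer in $G$ is the abelian group $G_0$.

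\subsection{The case of Euler number one}\label{eone}

Here $\Pi$ is simply transitive on $\Lambda$. So $H\cong\Pi/\Lambda_0$ acts simply transitively on $\Lambda/\Lambda_0$ by affine maps. The following five cases cover all subgroups of $G_0$.

\smallskip
\noindent\emph{(a) $H$ is trivial.} Then $\Pi=\Lambda$, which is Hirzebruch's example.

\smallskip
\noindent\emph{(b) $H$ contains $-1$.} This element has a unique fixed point on the largest quotient of $\Lambda/\Lambda_0$ of odd order. Since $H$ is abelian, all of $H$ fixes that point. By transitivity the quotient is trivial, so $H=\{\pm1\}$. Thus
\[
\Pi=\{p\mapsto(-1)^{\psi(v)}p+v : v\in\Lambda\}
\]
for a nonzero homomorphism $\psi:\Lambda\to\zz/2\zz$. The fixed points are the points $v/2$ with $\psi(v)=1$. Such a point lies on $\arr$ exactly when $v\in2\Lambda+\oo v_k$ for some $k$. The $v_k$ span four of the five lines in $\Lambda/2\Lambda\cong\ff_4^2$, so the condition is that $\psi$ vanishes on the fifth. There are three such $\psi$, and the scalar $\omega$ permutes them transitively. We get \emph{one} class.

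\smallskip
If $H=\langle h\rangle$ has order three, its linear action on $\Lambda/\Lambda_0\cong\zz/3\zz$ is trivial. Hence
\[
\Pi=\{p\mapsto h^{\phi(v)}p+v : v\in\Lambda\}
\]
for a unique nonzero homomorphism $\phi:\Lambda/(1-h)\Lambda\to\zz/3\zz$. Every such $\phi$ defines a group, and conjugation by a translation does not change $\phi$.

\smallskip
\noindent\emph{(c) $H$ is generated by $h=\diag(\omega,1)$ or by $h=\diag(1,\omega)$.} The coordinate fixed by $h$ identifies $\Lambda/(1-h)\Lambda$ with $\oo$. An element with $\phi(v)\ne0$ translates this coordinate nontrivially, so $\Pi$ acts freely on $\cc^2$. The group $G_0$ acts through $\mu_6$ on $\mathrm{Hom}(\oo,\zz/3\zz)\cong\oo/3\oo$. It has two orbits on the nonzero elements, of sizes two and six. The two choices of $h$ give \emph{four} classes in all.

\smallskip
\noindent\emph{(d) $H$ is generated by the scalar $\omega$.} The $v_k$ span all four lines of $\Lambda/\theta\Lambda\cong\ff_3^2$. So every point of $\theta^{-1}\Lambda$ lies on $\arr$, and every nonzero $\phi$ gives a free action on $U$. The group $G$ is transitive on the four possible kernels of $\phi$, and contains $-1$. We get \emph{one} class.

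\smallskip
\noindent\emph{(e) $H$ has odd order and contains $h=\diag(\omega,\omega^2)$.} The only direction of $\arr$ preserved by $h$ is $v_0$. So the fixed point $p=(x,y)$ of an element of $\Pi$ with linear part $h$ has $y\in\oo$. Since $(1-h)p\in\Lambda$, also $x\in\oo$. Thus these fixed points lie in $\oo^2\smallsetminus\Lambda$. They form a coset of $(1-h)^{-1}\Lambda_0$, and $\oo^2/\Lambda$ has order three, so $\Lambda_0\subseteq(1-h)\Lambda$. The latter lattice has index nine in $\Lambda$. Therefore $H=\mu_3\times\mu_3$ and $\Lambda_0=(1-h)\Lambda$.

The map $(x,y)\mapsto x+y$ identifies $\Lambda/\Lambda_0$ with $\oo/3\oo$. On this group, $h$ and the scalar $\omega$ act by affine maps
\[
\xi\mapsto\xi+\tau,\qquad \xi\mapsto\omega\xi+\gamma,
\]
and the pair $(\tau,\gamma)$ determines $\Pi$. The two maps commute and generate a simply transitive group exactly when $\tau=\pm\theta$ and $\gamma\not\equiv0\pmod\theta$.

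Each such pair gives a free action on $U$. Indeed, no nontrivial element of $\Pi$ fixes a point of $\Lambda$. The fixed points of the elements with linear part $h^{\pm1}$ lie in $\pm(1,0)+\Lambda$, and those of the elements with scalar linear part lie in $\theta^{-1}\Lambda$. All these points are on $\arr$. The other nontrivial linear parts are reflections. If an element with such a linear part had a fixed point, it would fix a line $x=a$ or $y=a$ with $a\in\oo$, and hence a point of $\Lambda$.

Conjugation by $\Lambda\rtimes H$ fixes $\tau$, and moves $\gamma$ transitively within its class modulo $\theta$. Conjugation by $-1$ changes both signs. So we get \emph{two} classes, distinguished by $\gamma\cdot(\tau/\theta)\in\ff_3^\times$.

\begin{proposition}\label{nine}
There are nine conjugacy classes of subgroups $\Pi<W$ that act freely on $U$ with $e(U/\Pi)=1$. Complex conjugation exchanges the two classes in \textup{(e)} and fixes the other seven.
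\end{proposition}

\begin{proof}
The count is $1+1+4+1+2$. Conjugation of $(x,y)$ preserves $\arr$, each group $H$, and the size of the orbit in (c). So it fixes the first seven classes. In (e), the conjugate group contains elements with linear parts $h^{-1}$ and $\omega^{-1}$, which act by $\xi\mapsto\xi+\overline\tau$ and $\xi\mapsto\omega^{-1}\xi+\overline\gamma$. Taking inverses, we find that its parameters are $-\overline\tau=\tau$ and $-\omega\overline\gamma\equiv-\gamma\pmod\theta$. So the invariant changes sign.
\end{proof}

\subsection{The case of Euler number two}

\begin{proposition}\label{ten}
There are ten conjugacy classes of subgroups $\Pi<W$ for which $\Gamma(\Pi)$ is small of Euler number two. The surface $\cc^2/\Pi$ is Abelian for two of them and bielliptic for the other eight.
\end{proposition}

\begin{proof}
By Lemma \ref{free}, a nontrivial element of $\Pi$ with a fixed point preserves a line of $\arr$. It rotates this line nontrivially, since it fixes no point of $\Lambda$. So all cusps have order one exactly when $\Pi$ acts freely on $\cc^2$. In that case every element of $H$ has the eigenvalue $1$, so $H$ is trivial or is one of the two groups in (c). Also $[\Lambda:\Lambda_0]=2|H|$.

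If $H$ is trivial, then $\Pi$ is the kernel of a nonzero $\psi:\Lambda\to\zz/2\zz$. Each $\psi$ vanishes on exactly one of the five lines of $\ff_4^2$. The scalar $\omega$ is transitive on the three $\psi$ that vanish on a given line, and $G$ has two orbits on the five lines. This gives two classes.

If $H=\langle h\rangle$ is as in (c), its linear action on $\Lambda/\Lambda_0\cong\zz/6\zz$ is trivial. So
\[
\Pi=\{p\mapsto h^{\phi(v)}p+v : v\in\ker\psi\}
\]
for unique nonzero homomorphisms $\psi:\oo\to\zz/2\zz$ and $\phi:\oo\to\zz/3\zz$, where $\oo=\Lambda/(1-h)\Lambda$. As in (c), each of the $3\cdot8$ pairs gives a free action on $\cc^2$, and the conjugacy classes are the orbits of $\mu_6$ on the pairs. This action is free, since $\omega$ fixes no $\psi$ and $-1$ fixes no $\phi$. So there are four classes for each of the two choices of $h$.
\end{proof}

\section{Recap of the Nine Examples}\label{recap}

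In each case of \S\ref{eone}, the toroidal compactification $\widehat{\cc}^2/\Pi$ is the blowup of $\cc^2/\Pi$ at one smooth point.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
Case & $H$ & Surfaces & Cusps & $\cc^2/\Pi$ & Singular points\\ \hline
(a) & trivial & $1$ & $4$ & Abelian & none\\
(b) & $\zz/2\zz$ & $1$ & $4$ & Kummer & $16\times\frac12(1,1)$\\
(c) & $\zz/3\zz$ & $4$ & $2$ & bielliptic & none\\
(d) & $\zz/3\zz$ & $1$ & $4$ & rational & $9\times\frac13(1,1)$\\
(e) & $(\zz/3\zz)^2$ & $2$ & $2$ & rational & $3\times\frac13(1,1)$, $3\times\frac13(1,-1)$\\ \hline
\end{tabular}
\end{center}

\smallskip
The cusps are the orbits of $\Pi$ on the lines of $\arr$. Since $\Pi$ is transitive on $\Lambda$, each direction fixed by $H$ gives one cusp. In (c) and (e) the directions $v_1,v_2,v_3$ are permuted transitively, and $\Lambda_0+\oo v_k=\Lambda$ for $k=1,2,3$. So these three directions together give one cusp.

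The singular points come from the fixed points of $H$ on $\cc^2/\Lambda_0$. There are $16$ for $-1$, and nine each for $\omega$ and $\diag(\omega,\omega^2)$. In (d) and (e) the scalar $\omega$ preserves no nonzero $1$-form or bicanonical form on $\cc^2/\Lambda_0$, so the quotient is rational by Castelnuovo's criterion. Cases (a) and (c) are the five surfaces of \cite{DS18}. The numbers of cusps agree with those computed in the appendix to \cite{Sto}.

\section{Proofs of Theorems \ref{main} and \ref{second}}\label{proofs}

Let $\Gamma$ be the lattice of a surface in either theorem. It is nonuniform and small. It is arithmetic by Proposition \ref{arithmetic}, so it is conjugate into $\Gamma_P$ or $\Gamma_S$ by Proposition \ref{reduction}. By Proposition \ref{intoS} we may assume that $\Gamma<\Gamma_S$. In particular all these lattices are commensurable. By Proposition \ref{containsU}, $\bb/\Gamma=U/\Pi$ for some $\Pi<W$ that acts freely on $U$. Conversely, every such $\Pi$ of finite index gives a complex hyperbolic surface.

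By Lemma \ref{distinct}, the biholomorphism classes are counted by Propositions \ref{nine} and \ref{ten}. An isometry between complex hyperbolic surfaces is holomorphic or antiholomorphic, so Proposition \ref{nine} also shows that there are eight isometry classes of Euler number one. Their compactifications are listed in \S\ref{recap}. For $e=2$, the compactification $\widehat{\cc}^2/\Pi$ is the blowup of $\cc^2/\Pi$ at the two points of $\Lambda/\Pi$. This proves both theorems, and Corollary \ref{cor} follows from Theorem \ref{main} and the table. \qed

\begin{remark}
The argument does not use the classification in \cite{DS18}, and so gives a second proof of it. This matters in the elliptic ruled case. There \cite[Lem.\ 3.3]{DS18} relies on the assertion that an \'etale map of elliptic curves cannot factor through a singular curve. Such factorizations do occur, for instance for the Albanese maps of the bielliptic examples. Theorem \ref{main} confirms that the conclusion of that lemma is correct.
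\end{remark}

\end{document}
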